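\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{algorithm}
\usepackage{algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\operatorname{\mathbf{E}}}
\renewcommand{\Pr}{\operatorname{\mathbf{Pr}}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\one}{\mathbf{1}}

\title{Online Stochastic Selection under Local Constraints:\\
tight prophet inequalities for bounded-degree conflicts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal \emph{prophet inequality} for selecting an independent set in a graph of maximum degree $\Delta$. Vertices arrive online with independent values from known distributions, and each must be accepted or rejected on arrival. Previous guarantees were either linear in $\Delta$ or dependent on the number of vertices. We show that the optimal competitive ratio is $\Theta(\log^2\Delta/\log\log\Delta)$, however large the graph is. For values in $\{0,1\}$ it is $(1+o(1))\ln\Delta/\ln\ln\Delta$.

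The algorithms do not need to know the arrival order. They apply to every downward-closed constraint whose minimal infeasible sets are connected in a graph of degree at most $\Delta$. In particular, they give polylogarithmic ratios for hypergraph matching, single-minded auctions and packing constraints with sparse rows and columns. The main step compares the prophet and the online algorithm through the partition function of a hard-core model. Online contention resolution cannot give these bounds: its optimal loss in this setting is $\Theta(\sqrt{\Delta})$. Our guarantees are information-theoretic, which is unavoidable under standard complexity assumptions.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Many online markets are very large, although each request competes with only a few others. A transmitter interferes with nearby transmitters, a reservation overlaps a limited number of other reservations, and a bidder shares items with a limited number of rivals. The basic model for such a market is a \emph{conflict graph}, in which the accepted requests must form an independent set. Its stochastic online version was studied by G\"obel et al.~\cite{GHKSV} and by Baek and Ma~\cite{BM}.

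We consider this problem in the framework of \emph{prophet inequalities}, which goes back to Krengel and Sucheston~\cite{KS} and is now a standard tool in mechanism design~\cite{HKS,CHMS}. Each element has an independent random value with a known distribution. The values are revealed one at a time, and the algorithm decides irrevocably whether to accept each element. It is $\alpha$-competitive if its expected value is at least a $1/\alpha$ fraction of the expected value of a prophet, who picks the best feasible set in hindsight.

Two kinds of guarantees are known. The first kind depends only on local parameters of the constraint, and the dependence is at least linear. A graph of maximum degree $\Delta$ has a proper $(\Delta+1)$-coloring, and accepting the best color class is $(\Delta+1)$-competitive. Baek and Ma~\cite{BM} replace $\Delta$ by the largest size of an independent set among the earlier neighbors of a vertex, which can still equal $\Delta$. Similarly, the known ratios are $O(q)$ for the intersection of $q$ matroids~\cite{KW} and $d+1$ for auctions with bundles of size at most $d$~\cite{CCFPW}.

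The second kind is polylogarithmic, but depends on the total number $n$ of elements. For an arbitrary downward-closed constraint of rank $r$, Rubinstein~\cite{Rub} obtained the ratio $O(\log n)$ for binary values and $O(\log n\log r)$ for general values. Rubinstein and Singla~\cite{RS} showed that two logarithmic factors are needed, and Zhang~\cite{Zhang} recently established the tight bound $\Theta(\log^2 n/\log\log n)$.

These results leave an exponential gap for large markets with sparse conflicts. Hard instances on $\Delta$ elements force only a polylogarithmic ratio, while the guarantees that hold for every $n$ are linear in $\Delta$. Can a large instance of degree $\Delta$ be much harder than an instance with only $\Delta$ elements? We show that it cannot. Table~\ref{tab:results} summarizes the bounds.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.6}
\begin{tabular}{|l|c|c|}
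\hline
 & Previous, independent of $n$ & This paper \\ \hline
Binary values & $O(\Delta)$ & \boldmath$(1+o(1))\ln\Delta/\ln\ln\Delta$ \textbf{(tight)} \\ \hline
General values & $O(\Delta)$ & \boldmath$\Theta(\log^2\Delta/\log\log\Delta)$ \textbf{(tight)} \\ \hline
\end{tabular}
\caption{Competitive ratios for conflict graphs of maximum degree $\Delta$.}
\label{tab:results}
\end{table}

\paragraph{Local constraints.}
Our algorithms do not require conflicts to be pairwise. We call a downward-closed constraint \emph{$\Delta$-local} if all of its minimal infeasible sets are connected in one graph of maximum degree at most $\Delta$. This includes sparse packing constraints. It also includes constraints with arbitrarily large minimal infeasible sets, such as the requirement that the accepted vertices of a bounded-degree graph induce a forest.

\subsection{Our Results}

\paragraph{General values.}
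Every $\Delta$-local constraint admits an $O(\log^2\Delta/\log\log\Delta)$-competitive algorithm that does not know the arrival order (Theorem~\ref{thm:general}). Every constraint on $n$ elements is $(n-1)$-local, so this contains the bound $O(\log^2 n/\log\log n)$ as a special case. We prove a matching lower bound for independent sets in a graph, with a known arrival order (Theorem~\ref{thm:lower}).

\paragraph{Binary values.}
For values in $\{0,1\}$ we obtain the optimal leading constant. Here the degree can be replaced by a smaller parameter $D$, the largest expected number of neighbors of value $1$. The ratio is $(1+o(1))\ln D/\ln\ln D$, even if the degree itself is unbounded (Theorem~\ref{thm:binary} and Proposition~\ref{prop:binary-lower}).

\paragraph{Sparse packing.}
Suppose that each element uses at most $q$ resources and each resource is usable by at most $\ell$ elements. For arbitrary demands and capacities we obtain the ratio $O(\log^2(q\ell)/\log\log(q\ell))$ (Corollary~\ref{cor:packing}). When $\ell$ is polynomial in $q$, this is an exponential improvement over the $O(q)$ bounds for $q$ partition matroids and for single-minded auctions. It complements the $\Omega(q/\log q)$ lower bound of Fotakis, Platanos and Tolias~\cite{FPT}, by showing that any instance with a nearly linear gap needs a resource shared by $\exp(q^{1/2-o(1)})$ elements.

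\subsection{Our Techniques}

A common route to a prophet inequality keeps only the probability with which the prophet selects each element, and rounds these probabilities by an online contention resolution scheme (OCRS)~\cite{FSZ}. This loses too much here. In Appendix~\ref{app:ocrs} we show that the best selectability for $\Delta$-local constraints is $\Theta(1/\sqrt\Delta)$. We therefore have to use the fact that the elements of the prophet's solution are valuable \emph{simultaneously}.

For binary values we do so through a generating function. Let $p_e$ be the probability that $e$ has value $1$. Give each feasible set $S$ the weight $\prod_{e\in S}sp_e$, and let $Z(s)$ be the total weight. All subsets of the prophet's solution contribute to $Z(s)$, so $\ln Z(s)$ is large whenever the prophet does well. On the other hand, the derivative of $\ln Z$ with respect to $\ln s$ is the mean size of a set sampled according to these weights, and an online algorithm can collect this amount up to a factor $\max\{1,s\}$. Locality ensures that $\ln Z(s)$ is still small at $s=1/(\Delta+1)$. It must then grow quickly somewhere in a range of $\ln s$ of length about $\ln\Delta$, and the algorithm operates at that point. The number of elements never enters the calculation.

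The online implementation is the simulate-and-replace procedure of Aminian, Niazadeh and Nuti~\cite{ANN}, with a small modification for $s>1$. Integrating the mean size to recover $\ln Z$ is standard in the study of the hard-core model; see Davies, Jenssen, Perkins and Roberts~\cite{DJPR}. What we add is the comparison of $Z(s)$ with the prophet.

For general values we separate a tail and bucket the remaining values geometrically, as in~\cite{Rub}. Our thresholds are local rather than global. There may be unboundedly many buckets, but buckets that are far apart never contain adjacent elements. Thus $O(\log\Delta)$ groups of buckets suffice, and all buckets in one group can be served at once.

\subsection{Related Work}

The lower bound for binary values is the disjoint-blocks instance of Babaioff, Immorlica and Kleinberg~\cite{BIK}, with the parameters tuned to give the leading constant. Our weighted lower bound follows the scheme of Rubinstein and Singla~\cite{RS}, in which light elements arrive first and encode the choices available among heavier ones. Zhang~\cite{Zhang} refined this scheme by allotting fewer code bits to more distant layers, and we use such an allotment as well. Their theorems are stated for general downward-closed families, and Zhang's already shows that Theorem~\ref{thm:general} is tight for that class. We give a self-contained construction on a tree in which all conflicts are pairwise.

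For intersections of $q$ partition matroids, the lower bound of order $\sqrt q$ from~\cite{KW} was improved by Saxena, Velusamy and Weinberg~\cite{SVW}, and then to $\Omega(q/\log q)$ in~\cite{FPT}. G\"obel et al.~\cite{GHKSV} study graphs of bounded inductive independence, with efficient algorithms and in more general input models.

\subsection{Paper Roadmap}

Section~\ref{sec:model} defines the model. Section~\ref{sec:binary} treats binary values, and Section~\ref{sec:general} reduces general values to that case. Section~\ref{sec:lower} proves the lower bounds, and Section~\ref{sec:discussion} lists open problems. The appendices show that the result cannot be obtained by contention resolution, and that the maximum degree cannot be replaced by the degeneracy.

\section{Model and Preliminaries}
\label{sec:model}

Let $E$ be a finite set and let $\F\subseteq 2^E$ be a downward-closed family of \emph{feasible} sets. We assume that all singletons are feasible, since other elements can be deleted.

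\subsection{Local Constraints}

\begin{definition}[$\Delta$-local constraint]
A graph $G$ on $E$ is an \emph{interaction graph} for $\F$ if every inclusion-minimal infeasible set induces a connected subgraph of $G$. The family $\F$ is \emph{$\Delta$-local} if it has an interaction graph of maximum degree at most $\Delta$.
\end{definition}

If $\F$ consists of the independent sets of a graph, that graph is an interaction graph for $\F$. We write $N(e)$ for the neighbors of $e$ in $G$, and $N[e]=N(e)\cup\{e\}$. We use two consequences of the definition.
\begin{enumerate}
\item[(L1)] Every independent set of $G$ is feasible. Indeed, a minimal infeasible set is connected and has at least two elements, so it contains an edge.
\item[(L2)] A union of disjoint feasible sets with no edges between them is feasible. Indeed, a connected subset of the union lies inside one of the sets.
\end{enumerate}
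For $C\subseteq E$, the induced graph $G[C]$ is an interaction graph for the family of feasible subsets of $C$.

\subsection{Prophet Inequalities}

Each element $e$ has a value $X_e\ge0$. The values are independent, with known distributions and finite means. The elements arrive in an order that is fixed before any randomness is drawn. When $e$ arrives, the algorithm sees $X_e$ and irrevocably accepts or rejects $e$. The accepted set must be feasible. The benchmark is
\[
\OPT=\E\Big[\max_{S\in\F}\sum_{e\in S}X_e\Big].
\]

\begin{definition}[competitive ratio]
An algorithm is \emph{$\alpha$-competitive} if its expected value is at least $\OPT/\alpha$. It is \emph{order-oblivious} if it is given $\F$ and the distributions, but not the arrival order.
\end{definition}

Our algorithms are order-oblivious, and their guarantees hold for every order. Our lower bounds hold for randomized algorithms that know the order and have unlimited computational power.

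\section{A $(1+o(1))\ln D/\ln\ln D$ Prophet Inequality for Binary Values}
\label{sec:binary}

In this section $X_e\in\{0,1\}$. We call $e$ \emph{active} if $X_e=1$, and write $p_e=\Pr[X_e=1]$. We delete the elements with $p_e=0$ and assume that some element remains. For $D\ge0$ define
\begin{equation}
\label{eq:R}
R(D)=\inf_{\theta\ge2}\ \frac{\ln(D+1)+\theta-1}{\ln(1+\theta)-1}.
\end{equation}
The denominator is positive because $\ln3>1$. Taking $\theta=\ln D/\ln\ln D$ shows that
\[
R(D)\le(1+o(1))\frac{\ln D}{\ln\ln D}\qquad\text{as }D\to\infty.
\]

\begin{theorem}
\label{thm:binary}
Let $G$ be an interaction graph for $\F$, and suppose that $\sum_{f\in N(e)}p_f\le D$ for every $e$. Then there is an order-oblivious $R(D)$-competitive algorithm. In particular, there is an $R(\Delta)$-competitive algorithm for every $\Delta$-local constraint with binary values.
\end{theorem}

For $s>0$ define the partition function, the hard-core distribution on $\F$, and its mean size by
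\begin{equation}
\label{eq:hardcore}
Z(s)=\sum_{S\in\F}\prod_{e\in S}sp_e,\qquad
\mu_s(S)=\frac1{Z(s)}\prod_{e\in S}sp_e,\qquad
m(s)=\E_{S\sim\mu_s}|S|=\frac{sZ'(s)}{Z(s)}.
\end{equation}
We first relate $m(s)$ to the algorithm, and then relate $Z(s)$ to the prophet.

\subsection{Following the Hard-Core Distribution Online}

Algorithm~\ref{alg:hardcore} maintains a random feasible set $S$ that contains all accepted elements and may contain others. At each arrival it resamples whether the new element belongs to $S$, and couples this step with the element's value.

\begin{algorithm}[h]
\caption{Hard-core algorithm with parameter $s>0$}
\label{alg:hardcore}
\begin{algorithmic}[1]
\STATE Let $c=\max\{1,s\}$ and sample $S\sim\mu_s$.
\FOR{each arriving element $e$}
\STATE Let $T=S\setminus\{e\}$.
\STATE Let $\pi=sp_e/(1+sp_e)$ if $T\cup\{e\}\in\F$, and $\pi=0$ otherwise.
\STATE If $e$ is active, accept it with probability $\pi/(cp_e)$.
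\STATE If $e$ was accepted, set $S=T\cup\{e\}$.
\STATE Otherwise set $S=T\cup\{e\}$ with probability $\dfrac{\pi-\pi/c}{1-\pi/c}$, and $S=T$ with the remaining probability.
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{lemma}
\label{lem:online}
For every arrival order, Algorithm~\ref{alg:hardcore} accepts a feasible set of active elements of expected size $m(s)/\max\{1,s\}$.
\end{lemma}

\begin{proof}
The probabilities are well defined, since $\pi/(cp_e)\le s/c\le1$ and $0\le\pi/c\le\pi<1$. The set $S$ is always feasible. Membership of $e$ in $S$ changes only when $e$ arrives, so $S$ contains all accepted elements. Hence the accepted set is feasible.

We claim that $S\sim\mu_s$ after every step. Suppose that this holds when $e$ arrives. The value $X_e$ is independent of the current $S$. Given $T$, the element $e$ is therefore accepted with probability $p_e\cdot\pi/(cp_e)=\pi/c$, and it belongs to the new $S$ with probability
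\[
\frac\pi c+\Big(1-\frac\pi c\Big)\frac{\pi-\pi/c}{1-\pi/c}=\pi.
\]
By~\eqref{eq:hardcore}, $\pi$ is exactly the conditional probability under $\mu_s$ that $e\in S$, given $S\setminus\{e\}=T$. This proves the claim. It also shows that $e$ is accepted with probability $\E[\pi]/c=\Pr_{S\sim\mu_s}[e\in S]/c$. Summing over $e$ proves the lemma.
\end{proof}

\subsection{Comparing the Partition Function with the Prophet}

The first bound holds for every downward-closed family.

\begin{lemma}
\label{lem:Zlower}
For every $s>0$, we have $\ln Z(s)\ge\OPT\cdot\ln(1+s)$.
\end{lemma}

\begin{proof}
Let $Y$ be the set of active elements, and let $I$ be a largest feasible subset of $Y$. By independence, $\prod_{e\in S}p_e=\Pr[S\subseteq Y]$. Every subset of $I$ is feasible, so
\[
Z(s)=\E\Big[\sum_{S\in\F,\ S\subseteq Y}s^{|S|}\Big]
\ge\E\Big[\sum_{S\subseteq I}s^{|S|}\Big]
=\E\big[(1+s)^{|I|}\big]\ge(1+s)^{\OPT}.
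\]
The last step is Jensen's inequality.
\end{proof}

The second bound is the only place in this section where we use the interaction graph.

\begin{lemma}
\label{lem:Zupper}
Let $s_0=1/(D+1)$. Then $\ln Z(s_0)\le\OPT$.
\end{lemma}

\begin{proof}
We use the Caro--Wei argument. Take a uniformly random ranking of $E$, and keep each active element that precedes all of its active neighbors. The resulting set is independent in $G$, and hence feasible by (L1). Let $d_e$ be the number of active neighbors of $e$. It is independent of $X_e$ and has mean at most $D$. Thus
\[
\OPT\ge\sum_ep_e\,\E\Big[\frac1{1+d_e}\Big]\ge s_0\sum_ep_e,
\]
again by Jensen's inequality. On the other hand, $Z(s_0)\le\prod_e(1+s_0p_e)\le\exp(s_0\sum_ep_e)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:binary}]
The function $m(s)/\max\{1,s\}$ is continuous and positive, and it tends to zero as $s\to0$ and as $s\to\infty$. Let $A$ be its maximum, and run Algorithm~\ref{alg:hardcore} at a maximizer. This choice does not depend on the arrival order. By Lemma~\ref{lem:online}, the expected value of the algorithm is $A$.

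We have $m(s)\le A$ for $s\le1$ and $m(s)\le sA$ for $s\ge1$. Since $(\ln Z)'(s)=m(s)/s$, every $\theta\ge2$ satisfies
\[
\ln Z(\theta)-\ln Z(s_0)
=\int_{s_0}^{1}\frac{m(s)}s\,ds+\int_1^\theta\frac{m(s)}s\,ds
\le A\big(\ln(D+1)+\theta-1\big).
\]
By Lemmas~\ref{lem:Zlower} and~\ref{lem:Zupper}, the left side is at least $\OPT\cdot(\ln(1+\theta)-1)$. Optimizing over $\theta$ gives $\OPT\le R(D)\cdot A$.
\end{proof}

\paragraph{Computational aspects.}
After choosing $s$ and sampling $S$, the algorithm needs one feasibility query per arrival. The preprocessing may take exponential time, and this should be expected. When all values equal $1$, the problem is maximum independent set in graphs of degree $\Delta$. For large constant $\Delta$, that problem is NP-hard to approximate within a factor of order $\Delta/\log^4\Delta$~\cite{Chan}. As in~\cite{Rub}, our bounds measure only the loss from not knowing the future.

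\section{An $O(\log^2\Delta/\log\log\Delta)$ Prophet Inequality for General Values}
\label{sec:general}

\begin{theorem}
\label{thm:general}
Let $\Delta\ge1$ and $J=\lceil2\log_2(\Delta+1)\rceil+2$. For every $\Delta$-local constraint and all independent nonnegative values, there is an order-oblivious algorithm with competitive ratio
\[
4+2J\cdot R(\Delta)=O\!\left(\frac{\log^2\Delta}{\log\log\Delta}\right).
\]
\end{theorem}

Fix an interaction graph $G$ of maximum degree at most $\Delta$. Write $X_e=\varphi_e(U_e)$, where $\varphi_e$ is nonincreasing and the variables $U_e$ are independent and uniform on $(0,1)$. On seeing $X_e$, the algorithm samples $U_e$ from its conditional distribution, so we may assume that it observes $U_e$. Define
\[
\rho=\frac1{2\Delta},\qquad
\Lambda=2(\Delta+1)^2,\qquad
t_e=\varphi_e(\rho),\qquad
h_e=\max_{f\in N[e]}t_f.
\]
We call $e$ \emph{rare} if $U_e\le\rho$. If $e$ is not rare, we call it \emph{small} when $X_e\le h_e/\Lambda$, and \emph{medium} otherwise. The value of a medium element lies in the interval
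\[
I_e=(h_e/\Lambda,\ t_e].
\]

\subsection{Rare and Small Elements}

Let $Q=\sum_e\E[X_e\one\{e\text{ is rare}\}]$.

\begin{lemma}
\label{lem:rare}
There is an order-oblivious algorithm with expected value at least $Q/2$. Moreover, the total value of all small elements is at most $Q$ in every realization.
\end{lemma}

\begin{proof}
Accept an element if it is rare and none of its neighbors has been accepted. The result is feasible by (L1). A rare element $e$ is certainly accepted if no neighbor of $e$ is rare. This event is independent of $U_e$ and has probability at least $1-\Delta\rho=1/2$. This proves the first statement.

A rare element $e$ has value at least $t_e$, so $Q\ge\rho\sum_et_e$. Each element belongs to at most $\Delta+1$ closed neighborhoods. The small elements therefore have total value at most
\[
\frac1\Lambda\sum_eh_e\le\frac{\Delta+1}\Lambda\sum_et_e\le\frac{2\Delta(\Delta+1)}\Lambda\,Q\le Q.\qedhere
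\]
\end{proof}

\subsection{Medium Elements}

The \emph{level} of a number $x>0$ is $\lfloor\log_2x\rfloor$.

\begin{lemma}
\label{lem:levels}
Let $f\in N[e]$, $x\in I_e$ and $y\in I_f$. If the levels of $x$ and $y$ are congruent modulo $J$, then they are equal.
\end{lemma}

\begin{proof}
Since $e\in N[f]$, we have $x\le t_e\le h_f<\Lambda y$. By symmetry, $y<\Lambda x$. The two levels thus differ by less than $\log_2\Lambda+1\le J$.
\end{proof}

For $r\in\{0,\dots,J-1\}$, call $e$ \emph{$r$-active} if it is medium and the level of $X_e$ is congruent to $r$ modulo $J$. Let
\[
\OPT_r=\E\Big[\max_{S\in\F}\sum_{e\in S}X_e\one\{e\text{ is $r$-active}\}\Big].
\]

\begin{lemma}
\label{lem:medium}
For every $r$, there is an order-oblivious algorithm with expected value at least $\OPT_r/(2R(\Delta))$.
\end{lemma}

\begin{proof}
Let $E_r$ be the set of elements that are $r$-active with positive probability. By Lemma~\ref{lem:levels} with $f=e$, an element $e\in E_r$ has the same level whenever it is $r$-active. By the same lemma, this level is equal for adjacent elements of $E_r$. Each connected component $C$ of $G[E_r]$ therefore has a single level $j_C$, and its $r$-active elements have values in $[2^{j_C},2^{j_C+1})$.

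Consider the binary instance on $C$ in which the active elements are the $r$-active ones. These events are independent, and the feasible subsets of $C$ form a $\Delta$-local family. Let $B_C$ be the prophet's value in this instance. Restricting a feasible set to each component gives
\[
\OPT_r\le\sum_C2^{j_C+1}B_C.
\]
Run the algorithm of Theorem~\ref{thm:binary} separately on every component, and reject the elements outside $E_r$. There are no edges between components, so the union of the accepted sets is feasible by (L2). Its expected value is at least $\sum_C2^{j_C}B_C/R(\Delta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Split the prophet's solution into its rare, small and $r$-active elements. Lemma~\ref{lem:rare} gives
\[
\OPT\le2Q+\sum_{r=0}^{J-1}\OPT_r.
\]
Let $g$ be the largest of the $J+1$ numbers $Q/2$ and $\OPT_r/(2R(\Delta))$. None of them depends on the arrival order. Run the corresponding algorithm from Lemma~\ref{lem:rare} or Lemma~\ref{lem:medium}. Its expected value is at least $g$, while $\OPT\le4g+2J\,R(\Delta)\,g$.
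\end{proof}

\subsection{Sparse Packing Constraints}

\begin{corollary}
\label{cor:packing}
Let $\F=\{S:A\one_S\le b\}$, where $A$ and $b$ are nonnegative. Suppose that $A$ has at most $q$ nonzero entries per column and at most $\ell$ per row. Then there is an order-oblivious algorithm with competitive ratio
\[
O\!\left(\frac{\log^2(q\ell)}{\log\log(q\ell)}\right).
\]
For binary values the ratio is at most $R(q\ell)$.
\end{corollary}

\begin{proof}
Join two elements if some row is nonzero in both of their columns. This graph has maximum degree at most $q\ell$. A minimal infeasible set violates some row, and by minimality each of its elements has a nonzero entry in that row. It is therefore a clique, and $\F$ is $q\ell$-local. Apply Theorems~\ref{thm:general} and~\ref{thm:binary}.
\end{proof}

This covers intersections of $q$ partition matroids with parts of size at most $\ell$. It also covers auctions in which each bidder wants a fixed bundle of at most $q$ items and each item is wanted by at most $\ell$ bidders, with arbitrary supplies. In these settings a gap of $q^{1-o(1)}$ requires $\ell\ge\exp(q^{1/2-o(1)})$. For binary values it requires $\ell\ge\exp(q^{1-o(1)})$.

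\section{Lower Bounds for Conflict Graphs}
\label{sec:lower}

In this section the feasible sets are the independent sets of a graph. We begin with binary values, whose hard instance is also the building block of the weighted construction.

\subsection{Warm-up: Binary Values}

\begin{proposition}
\label{prop:binary-lower}
There are graphs of maximum degree at most $\Delta$, with i.i.d.\ binary values, on which no online algorithm has competitive ratio below $(1-o(1))\ln\Delta/\ln\ln\Delta$.
\end{proposition}

\begin{proof}
For an integer $\lambda\ge3$, let $p=1/(\lambda\ln\lambda)$ and $N=\lceil p^{-\lambda}\ln\lambda\rceil$. Take the complete $N$-partite graph with parts of size $\lambda$, and let each vertex be active with probability $p$.

With probability at least $1-\exp(-Np^\lambda)\ge1-1/\lambda$, some part is entirely active. Hence $\OPT\ge\lambda-1$. After its first acceptance, an online algorithm is confined to a single part, whose later vertices have expected total value at most $\lambda p$. Its expected value is thus at most $1+1/\ln\lambda$.

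The graph has $N\lambda=\exp((1+o(1))\lambda\ln\lambda)$ vertices. The largest $\lambda$ with $N\lambda\le\Delta$ is $(1+o(1))\ln\Delta/\ln\ln\Delta$.
\end{proof}

\subsection{General Values}

\begin{theorem}
\label{thm:lower}
For every sufficiently large $\Delta$, there are a graph with at most $\Delta$ vertices, independent two-point values and a known arrival order for which every online algorithm has competitive ratio $\Omega(\log^2\Delta/\log\log\Delta)$.
\end{theorem}

We place a complete multipartite graph at every node of a tree. The prophet will use all the nodes. An online algorithm that uses many descendants of a node will leave itself too few choices at that node.

\paragraph{The instance.}
Let $L=\lfloor(\log_2\Delta)/9\rfloor$, which we assume to be large, and set
\[
k=6L,\qquad M=8L+9,\qquad p=L^{-4},\qquad
\lambda=\Big\lfloor\frac L{2\log_2L}\Big\rfloor,\qquad
b_d=\Big\lceil\frac k{4^d}\Big\rceil\quad(1\le d\le L).
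\]
These parameters satisfy
\begin{equation}
\label{eq:params}
\sum_{d=1}^Lb_d\le\frac k3+L=3L,\qquad
p^\lambda\ge2^{-2L},\qquad
(L+1)M\lambda p\le1.
\end{equation}

Take a complete $4$-ary tree with leaves at height $0$ and root at height $L$. It has at most $4^{L+1}$ nodes. A node $v$ at height $h$ has \emph{weight} $w_v=4^h$, the number of leaves below it. The nodes at any one height have total weight $W=4^L$, and every antichain has total weight at most $W$. Ancestors and descendants are always strict.

Each node has the set of \emph{options} $O=\{0,1\}^k$. Fix disjoint blocks of $b_1,\dots,b_L$ bit positions, and let $o[d]$ denote the $d$-th block of an option $o$. By~\eqref{eq:params}, at least $3L$ positions belong to no block. Whenever $u$ is the ancestor of $v$ at distance $d$, we have a function
\[
H_{uv}:O\to\{0,1\}^{b_d},
\]
which is chosen in Lemma~\ref{lem:hash} below. An option $o$ at $v$ \emph{agrees} with an option $o'$ at $u$ if $o[d]=H_{uv}(o')$.

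The vertices of the conflict graph are the triples $(v,o,i)$, where $v$ is a node, $o\in O$ and $1\le i\le\lambda$. Two vertices are adjacent in the following two cases:
\begin{enumerate}
\item they belong to different options at the same node;
\item one of their nodes is an ancestor of the other, and their options do not agree.
\end{enumerate}
Vertex $(v,o,i)$ has value $w_v$ with probability $p$, and value $0$ otherwise. The vertices arrive in order of increasing height, with ties broken in any fixed way. Their number is at most $4^{L+1}2^{6L}\lambda\le2^{9L}\le\Delta$.

\begin{lemma}
\label{lem:hash}
The functions $H_{uv}$ can be chosen with the following property. Let $T$ be a set of descendants of $u$ with $\sum_{v\in T}w_v\ge2w_u$, and fix an option at each node of $T$. Then fewer than $M$ options at $u$ agree with all of them.
\end{lemma}

\begin{proof}
Choose all function values independently and uniformly. For $u$ and $T$ as in the statement, let $b(T)=\sum_{v\in T}b_{d(u,v)}$, where $d(u,v)$ is the distance in the tree. We have
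\[
b(T)\ge|T|\qquad\text{and}\qquad b(T)\ge k\sum_{v\in T}\frac{w_v}{w_u}\ge2k.
\]
If the property fails for $u$ and $T$, there is a set of $M$ options on which every $H_{uv}$ with $v\in T$ is constant. For a fixed set of $M$ options, this has probability
\[
2^{-(M-1)b(T)}\le2^{-\frac32(M-1)k}\cdot2^{-\frac14(M-1)|T|}
=2^{-\frac32(M-1)k}\cdot4^{-(L+1)|T|}.
\]
The sum of the last factor over all sets $T$ of nodes is at most $(1+4^{-(L+1)})^{4^{L+1}}<3$. There are at most $4^{L+1}$ choices of $u$ and at most $2^{kM}$ sets of $M$ options. The total failure probability is therefore at most
\[
3\cdot4^{L+1}\cdot2^{kM-\frac32(M-1)k}=3\cdot2^{8L+2-24L(L+1)}<1.\qedhere
\]
\end{proof}

Fix such functions. They are part of the instance and are known to the algorithm.

\begin{lemma}
\label{lem:prophet}
$\OPT\ge(L+1)\lambda W/2$.
\end{lemma}

\begin{proof}
We choose one option at each node, starting at the root. The choices at the ancestors of $v$ prescribe at most $3L$ bits, in disjoint blocks. Hence at least $2^{3L}$ options at $v$ agree with all of those choices. Among them, choose an option whose $\lambda$ vertices all have positive value if there is one, and an arbitrary option otherwise. The vertices of all chosen options form an independent set.

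The choices at the ancestors of $v$ are independent of the values at $v$. By~\eqref{eq:params}, the probability of finding no suitable option at $v$ is at most
\[
(1-p^\lambda)^{2^{3L}}\le\exp(-2^L)\le1/2.
\]
Thus $v$ contributes at least $\lambda w_v/2$ in expectation. Finally, $\sum_vw_v=(L+1)W$.
\end{proof}

\begin{lemma}
\label{lem:gambler}
Every online algorithm has expected value at most $5W$.
\end{lemma}

\begin{proof}
Call a node \emph{used} if the algorithm accepts one of its vertices. Call $u$ \emph{pinned} if its used descendants have total weight at least $2w_u$. We divide the algorithm's value into three parts.

\emph{Vertices at pinned nodes.} Before any vertex of $u$ arrives, it is determined whether $u$ is pinned and which options were used at its descendants. If $u$ is pinned, Lemma~\ref{lem:hash} leaves fewer than $M$ options available at $u$. Their vertices have conditional expected total value at most $M\lambda p\,w_u$. Summing over $u$ gives at most $(L+1)M\lambda p\,W\le W$.

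\emph{Vertices at unpinned nodes, other than the first accepted there.} After the first acceptance at a node $u$, only later vertices of the same option can be accepted at $u$. Their conditional expected total value is at most $\lambda p\,w_u$. Summing over $u$ again gives at most $W$.

\emph{First accepted vertices at unpinned nodes.} Let $\mathcal U$ be the set of nodes that are used and not pinned. This part of the value is at most $\sum_{u\in\mathcal U}w_u$. Let $\mathcal U^*$ consist of the nodes of $\mathcal U$ that have no ancestor in $\mathcal U$. It is an antichain, and every node of $\mathcal U$ lies in the subtree of some $u\in\mathcal U^*$. Since such a node $u$ is not pinned, the used nodes in its subtree, including $u$, have total weight less than $3w_u$. In every realization, therefore,
\[
\sum_{u\in\mathcal U}w_u\le3\sum_{u\in\mathcal U^*}w_u\le3W.\qedhere
\]
\end{proof}

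\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By Lemmas~\ref{lem:prophet} and~\ref{lem:gambler}, the competitive ratio is at least
\[
\frac{(L+1)\lambda}{10}=\Omega\!\left(\frac{L^2}{\log L}\right)=\Omega\!\left(\frac{\log^2\Delta}{\log\log\Delta}\right).\qedhere
\]
\end{proof}

\section{Discussion}
\label{sec:discussion}

Up to a constant factor, the worst-case loss from deciding online under a $\Delta$-local constraint is already attained by a graph with $\Delta$ vertices. Several questions remain.
\begin{enumerate}
\item What is the leading constant for general values? Is it the same for conflict graphs and for all local constraints?
\item Can the same ratios be achieved in polynomial time, given an oracle for the offline problem?
\item Lemma~\ref{lem:online} requires the order to be fixed in advance. What is the optimal dependence on $\Delta$ when the adversary chooses the order after seeing the algorithm's decisions?
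\item Corollary~\ref{cor:packing} is useful when $\log\ell$ is at most about $\sqrt q$. What is the optimal ratio for $q$ partition matroids as a joint function of $q$ and the part size $\ell$?
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{ANN} M.~R. Aminian, R.~Niazadeh and P.~Nuti. Stationary online contention resolution schemes: theory and applications to Bayesian online resource allocation. arXiv:2603.21532, 2026.

\bibitem{BIK} M.~Babaioff, N.~Immorlica and R.~Kleinberg. Matroids, secretary problems, and online mechanisms. In \emph{SODA}, 2007.

\bibitem{BM} J.~Baek and W.~Ma. Prophet inequalities on the intersection of a matroid and a graph. arXiv:1906.04899, 2019.

\bibitem{Chan} S.~O. Chan. Approximation resistance from pairwise-independent subgroups. \emph{Journal of the ACM}, 63(3), 2016.

\bibitem{CHMS} S.~Chawla, J.~Hartline, D.~Malec and B.~Sivan. Multi-parameter mechanism design and sequential posted pricing. In \emph{STOC}, 2010.

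\bibitem{CCFPW} J.~Correa, A.~Cristi, A.~Fielbaum, T.~Pollner and S.~M. Weinberg. Optimal item pricing in online combinatorial auctions. In \emph{IPCO}, 2022.

\bibitem{DJPR} E.~Davies, M.~Jenssen, W.~Perkins and B.~Roberts. Independent sets, matchings, and occupancy fractions. \emph{Journal of the London Mathematical Society}, 96(1), 2017.

\bibitem{FSZ} M.~Feldman, O.~Svensson and R.~Zenklusen. Online contention resolution schemes. In \emph{SODA}, 2016.

\bibitem{FPT} D.~Fotakis, C.~Platanos and T.~Tolias. A nearly tight lower bound for matroid intersection prophet inequalities. arXiv:2609.20696, 2026.

\bibitem{GHKSV} O.~G\"obel, M.~Hoefer, T.~Kesselheim, T.~Schleiden and B.~V\"ocking. Online independent set beyond the worst-case: secretaries, prophets, and periods. In \emph{ICALP}, 2014.

\bibitem{HKS} M.~T. Hajiaghayi, R.~Kleinberg and T.~Sandholm. Automated online mechanism design and prophet inequalities. In \emph{AAAI}, 2007.

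\bibitem{KW} R.~Kleinberg and S.~M. Weinberg. Matroid prophet inequalities. In \emph{STOC}, 2012.

\bibitem{KS} U.~Krengel and L.~Sucheston. Semiamarts and finite values. \emph{Bulletin of the American Mathematical Society}, 83(4), 1977.

\bibitem{Rub} A.~Rubinstein. Beyond matroids: secretary problem and prophet inequality with general constraints. In \emph{STOC}, 2016.

\bibitem{RS} A.~Rubinstein and S.~Singla. Secretary, prophet, and stochastic probing via big-decisions-first. arXiv:2604.00437, 2026.

\bibitem{SVW} R.~R. Saxena, S.~Velusamy and S.~M. Weinberg. An improved lower bound for matroid intersection prophet inequalities. In \emph{ITCS}, 2023.

\bibitem{Zhang} H.~Zhang. Tight bounds for downward-closed prophet and secretary problems. arXiv:2611.16880, 2026.

\end{thebibliography}

\appendix

\section{Contention Resolution: a $\Theta(\sqrt\Delta)$ Loss}
\label{app:ocrs}

Let $x$ be a convex combination of indicator vectors of feasible sets, and let each element $e$ be active independently with probability $x_e$. An OCRS is an online algorithm that accepts a feasible set of active elements. It is \emph{$c$-selectable} if it accepts each $e$ with probability at least $cx_e$.

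\begin{proposition}
For $\Delta\ge1$, every $\Delta$-local constraint has a $1/(8\sqrt\Delta)$-selectable OCRS for every such $x$. For some conflict graph of maximum degree at most $\Delta$ and some $x$, no OCRS has selectability above $2/\lfloor\sqrt\Delta\rfloor$.
\end{proposition}

\begin{proof}
Run one of the following two rules, each with probability $1/2$.

The first rule samples a feasible set with marginals $x$ and accepts its active elements. It accepts $e$ with probability $x_e^2$, which is at least $x_e/\sqrt\Delta$ when $x_e\ge1/\sqrt\Delta$.

The second rule considers only elements with $x_e<1/\sqrt\Delta$. It marks each active one independently with probability $1/(2\sqrt\Delta)$, and accepts a marked element if no neighbor has been accepted. The result is feasible by (L1). Each element is marked with probability at most $1/(2\Delta)$, so with probability at least $1/2$ no neighbor of $e$ is marked. Hence $e$ is accepted with probability at least $x_e/(4\sqrt\Delta)$.

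For the second statement, let $N=\lfloor\sqrt\Delta\rfloor$ and take the complete $N$-partite graph with parts of size $N$. The vector with all entries $1/N$ is the average of the indicator vectors of the parts, and its entries sum to $N$. As in Proposition~\ref{prop:binary-lower}, an online algorithm accepts at most $1+N\cdot(1/N)=2$ active vertices in expectation. Thus $cN\le2$.
\end{proof}

\section{Bounded Degeneracy: a Linear Lower Bound}
\label{app:degeneracy}

A graph is \emph{$d$-degenerate} if its vertices can be ordered so that each has at most $d$ later neighbors. Such a graph is $(d+1)$-colorable, so accepting the best color class is $(d+1)$-competitive. Iterating the classical two-element example shows that this cannot be improved.

\begin{proposition}
For every $d\ge1$ and $\varepsilon>0$, there is an instance on a $d$-degenerate graph for which no online algorithm has competitive ratio below $d+1-\varepsilon$.
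\end{proposition}

\begin{proof}
Fix $\eta\in(0,1)$. The instance $\mathcal I_0$ is a single vertex of value $u_0=1$. For $j\ge1$, the instance $\mathcal I_j$ consists of $B_j$ independent copies of $\mathcal I_{j-1}$, which arrive one after another, followed by a root adjacent to all of their vertices. Let $u_j=B_ju_{j-1}$. The root has value $u_j/\eta$ with probability $\eta$, and value $0$ otherwise. In $\mathcal I_d$, each vertex has at most $d$ later neighbors.

Let $P_j$ and $V_j$ be the expected values of the prophet and of the best online algorithm on $\mathcal I_j$, so that $P_0=V_0=1$. The prophet can take the root when its value is positive, and solve the copies otherwise. Thus $P_j\ge u_j+(1-\eta)B_jP_{j-1}$, which gives
\[
P_d/u_d\ge\sum_{i=0}^d(1-\eta)^i.
\]

Let $W_{j-1}$ be the largest possible total value of $\mathcal I_{j-1}$, and choose $B_j$ so large that $W_{j-1}\le\eta u_j$. If an online algorithm accepts nothing before the root, its conditional expected value is at most $u_j$. Otherwise it loses the root. It then gets at most $W_{j-1}$ from the first copy in which it accepts a vertex, and at most $V_{j-1}$ in conditional expectation from each later copy. Hence
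\[
V_j\le\eta u_j+\max\{u_j,\ B_jV_{j-1}\}.
\]
By induction, $V_d/u_d\le1+d\eta$. Letting $\eta\to0$ proves the proposition.
\end{proof}

\end{document}
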